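\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=28mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{question}[theorem]{Question}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\one}{\mathbf 1}
\newcommand{\cE}{\mathcal E}
\newcommand{\cB}{\mathcal B}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\tmix}{t_{\mathrm{mix}}}
\newcommand{\trel}{t_{\mathrm{rel}}}

\title{Mixing time of flips on non-crossing spanning trees}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine, up to logarithmic factors, the mixing time of the flip chain on non-crossing spanning trees of $n+1$ points in convex position:
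\[
 c\,n^2(\log n)^{-C}\le \tmix\le C\,n^2\log n .
\]
This addresses a problem of Anand, Feng, Freifeld, Guo, Jerrum and Wang, whose bounds were $\Omega(n)$ and $O(n^8\log n)$. The relaxation time is $O(n^2)$, and the same estimates hold for flips on $k$-angulations of a convex polygon, for every fixed $k$. The upper bounds come from an operator inequality between the flip Laplacian and the rotation of the polygon. The lower bound uses a coefficient of a complex polynomial built from the dissection.
\end{abstract}

\noindent\textbf{Keywords.} Mixing times; non-crossing trees; polygon dissections; spectral gap.

\medskip
\noindent\textbf{2020 MSC.} Primary 60J10; Secondary 05C81, 60C05, 30C10.

\section{Main result and setup}

The edge exchange walk on spanning trees of a complete graph with $n$ vertices mixes in $O(n\log n)$ steps~\cite{CGM}. If the vertices are in convex position and edges may not cross, the trees no longer form the bases of a matroid, and even a polynomial bound is recent. We show that the constraint slows the walk by a factor $n$, up to logarithms.

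Fix $n+1$ points in convex position. A step of the \emph{flip chain} $P$ deletes a uniform edge of the current non-crossing spanning tree. It then adds an edge chosen uniformly among those that give a non-crossing spanning tree again, the deleted edge included. The chain is reversible for the uniform measure. We write $\trel$ for the inverse spectral gap and $\tmix$ for the worst-case time to reach total variation distance $1/4$.

Anand, Feng, Freifeld, Guo, Jerrum and Wang~\cite{AFFGJW} proved $\tmix(P)=O(n^8\log n)$ by comparison with a chain on lattice paths. They noted that the only known lower bound was $\Omega(n)$, and their first open problem is the following.

\begin{question}\label{q:main}
What is the correct order of $\tmix(P)$?
\end{question}

Earlier work concentrated on triangulations of a convex polygon, for which Aldous~\cite{Aldous} predicted relaxation time $n^{3/2}$. Molloy, Reed and Steiger~\cite{MRS} proved a lower bound of that order on the mixing time. Successive upper bounds are $O(n^5\log n)$ by McShine and Tetali~\cite{MT}, $O(n^3\log^3n)$ by Eppstein and Frishberg~\cite{EF}, and $n^2(\log n)^{O(1)}$ by Alev, Frishberg, Sarantis and Tetali~\cite{AFST}. For $k$-angulations with $k\ge4$, the bound in~\cite{EF} is quasipolynomial.

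Our main theorem answers Question~\ref{q:main} up to a power of $\log n$. We do not determine that power.

\begin{theorem}\label{thm:main}
There are constants $c,C>0$ such that, for all large $n$,
\begin{equation}\label{eq:main}
 \frac{c\,n^2}{(\log n)^{C}}\le\trel(P)\le Cn^2,
 \qquad
 \frac{c\,n^2}{(\log n)^{C}}\le\tmix(P)\le Cn^2\log n .
\end{equation}
\end{theorem}

Non-crossing trees are quadrangulations in disguise, and we work with general dissections. Fix $k\ge3$, and put $q=k-2$ and $N=qn+2$. Let $\Omega_n$ be the set of dissections of a convex $N$-gon into $n$ \emph{cells} with $k$ sides each. A \emph{flip} removes a diagonal and inserts another main diagonal of the resulting $(2k-2)$-gon. The walk $P_k$ holds with probability $1/2$ and otherwise performs a uniform flip.

\begin{theorem}\label{thm:k}
For every fixed $k$, the bounds \eqref{eq:main} hold for $P_k$, with constants depending on $k$.
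\end{theorem}

Our concern is $k\ge4$. The proof also covers $k=3$, where the lower bound exceeds the prediction in~\cite{Aldous}. It does not use the bounds quoted above.

\subsection{Proof outline}

Let $L$ be the Laplacian of the flip graph and $R$ the rotation of the polygon by one vertex. The main inequality is
\begin{equation}\label{eq:rot}
 |1-R|\le C L .
\end{equation}
To prove it, we cut the diagonals at random one after another and rotate all the resulting pieces. This interpolates between $R$ and the identity, and a cancellation bounds the derivative by the Dirichlet form. By \eqref{eq:rot}, moving a subtree to any other side of the polygon costs $O(n)$ in the Poincar\'e inequality for $L$. Boundedly many such moves erase the large-scale shape, and induction handles the smaller scales.

For the lower bound, we encode a dissection by a polynomial whose nonzero critical values lie on the unit circle. A coefficient of this polynomial has only nonnegative Fourier modes under each local rotation. The local rotations add up to a global one, under which the coefficient has frequency $O(1/n)$. Hence the coefficient has small energy.

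\subsection{Notation}

Constants $c,C$ depend only on $k$. Expectations and norms on $\Omega_n$ refer to the uniform measure, and functions may be complex. Set
\[
 Lf(T)=\sum_{T'\sim T}\bigl(f(T)-f(T')\bigr),\qquad
 \cE(f)=\langle f,Lf\rangle=\tfrac12\E\sum_{T'\sim T}|f(T)-f(T')|^2 .
\]
Let $t(n)$ be the inverse spectral gap of $L$, with $t(1)=0$. The operators $L$ and $R$ commute. Let $K(n)$ be the least number such that $|1-\zeta|\le K(n)\lambda$ whenever $Lf=\lambda f$, $f\circ R=\zeta f$ and $f\ne0$. Write $t^*(x)$ and $K^*(x)$ for the maxima over $n\le x$. If $\bar f$ is the average of $f$ over all rotations, then
\begin{equation}\label{eq:avg}
 \|f-\bar f\|^2\le CnK(n)\cE(f),
\end{equation}
because $|1-\zeta|\ge4/N$ when $\zeta\ne1$.

The \emph{size} of a subpolygon is its number of cells. A set $M$ of diagonals cuts the polygon into \emph{pieces}. Given $M\subseteq T$, their dissections are independent and uniform.

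Number the vertices $0,\dots,N-1$. Call the side from $N-1$ to $0$ the \emph{root} and the other sides \emph{leaves}, so that $T$ is a $(k-1)$-ary plane tree. The Fuss--Catalan numbers satisfy $F_n=|\Omega_n|\sim c\mu^nn^{-3/2}$ for some $\mu=\mu(k)$. The \emph{walk} of $T$ starts at $1$ and reads $T$ in preorder, with step $q$ for a cell and $-1$ for a leaf. For uniform $T$ it is a mean-zero random walk conditioned on an event of probability at least $cn^{-3/2}$. The number $\gamma_i$ of cells read between leaves $i-1$ and $i$ is the number of cells with smallest vertex $i-1$. Before conditioning, the $\gamma_i$ are independent geometric variables.

\section{Preliminaries}

\subsection{Paths through fans}

A \emph{fan} is a connected set of cells with a common vertex. A dissected subpolygon is an \emph{$r$-fan} if it is a union of at most $r$ fans. For a subpolygon $Q$ and a dissection $y$ of its complement, let $e_{Q,y}(f)$ be the sum of the squared increments of $f(\cdot,y)$ over all flips between $5$-fan dissections of $Q$.

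\begin{lemma}\label{lem:fans}
If $x,x'$ are $2$-fan dissections of a subpolygon $Q$ of size $m$, then
\[
 |f(x,y)-f(x',y)|^2\le4m\,e_{Q,y}(f).
\]
In any dissection, a given cell lies in at most $Cm^{15}$ $5$-fans of size at most $m$. Consequently,
\begin{equation}\label{eq:overlap}
 \sum_{|Q|\le m}\sum_y e_{Q,y}(f)\le Cm^{15}F_n\,\cE(f).
\end{equation}
\end{lemma}

\begin{proof}
Fix a vertex $v$ of $Q$ and start from $x$. While some diagonal of $Q$ separates a cell containing $v$ from a cell not containing $v$, flip it to a diagonal through $v$. At most $m$ flips lead to the fan at $v$. At each stage, the cells containing $v$ cover a connected union of cells of $x$. Each fan of $x$ leaves at most two fans outside that union, so every intermediate dissection is a $5$-fan. Do the same for $x'$ and apply Cauchy--Schwarz.

For the count, list the five fans so that the first contains the given cell and each later one meets or borders an earlier one. Each is specified by one such cell, its common vertex and its two ends, in at most $Cm^3$ ways.
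\end{proof}

\subsection{Entropy and central cells}

The next lemma uses the central cell decomposition of~\cite{MRS,EF}. Its use for entropy follows~\cite{AFST}.

\begin{lemma}\label{lem:ent}
For $2\le m\le n$ and real $f$,
\[
 \Ent(f^2)\le\alpha(m)\cE(f)+C\frac nm\log n\,\|f\|^2,
 \qquad \alpha(m)=C\log m\sum_{i\ge0}t^*(m2^{-i}).
\]
\end{lemma}

\begin{proof}
The central cell is the lowest cell whose subtree contains more than half of the cells. Given this cell, the remaining pieces are independent, uniform and of size at most $n/2$. Each possible central cell has probability at least $n^{-C}$. For a probability measure with smallest atom $\pi_*\le1/2$, one has $\Ent(G)\le C\log(1/\pi_*)\Var(\sqrt G)$~\cite[Corollary~A.4]{DS}. For $G=\E[f^2\mid\text{central cell}]$, this gives
\[
 \Ent(G)\le C\log n\,\Var(f)\le Ct(n)\log n\,\cE(f).
\]
The chain rule, tensorization and induction now give $\Ent(f^2)\le\alpha(n)\cE(f)$.

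For general $m$, keep revealing central cells until all pieces have size at most $m$. The pieces encountered with size in $(2^im,2^{i+1}m]$ are disjoint, so at most $2n/m$ cells are revealed. Every outcome therefore has probability at least $n^{-Cn/m}$. The entropy of the conditional expectation of $f^2$ is then at most $C(n/m)\log n\,\|f\|^2$. Apply the first part in the final pieces.
\end{proof}

\subsection{Non-crossing trees and quadrangulations}

Let $k=4$ and colour the $2n+2$ vertices alternately black and white. Each cell has one diagonal joining two black vertices, and these $n$ segments form a non-crossing spanning tree. This is a standard bijection. To invert it, note that each region cut out by the tree contains one white vertex, and join that vertex to all black vertices of the region. Let $\cE_P$ be the Dirichlet form of $P$.

\begin{lemma}\label{lem:compare}
For every $f$, we have $\cE(f)\le8n\cE_P(f)$. If $|f|\le1$, then
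\[
 n\cE_P(f)\le C(\log n)^{40}\cE(f)+Cn^{-5}.
\]
\end{lemma}

\begin{proof}
Let $m_{T,e}$ be the mean of $f$ over the trees containing $T-e$. Then $n\cE_P(f)=\E\sum_e|f(T)-m_{T,e}|^2$. A flip in a hexagon with black vertices $a,b,c$ replaces the tree edges $ab,ac$ by $ab,bc$ or by $ac,bc$. Thus it exchanges one edge, and at most four flips delete a given edge. Comparing both ends of each flip with their common mean proves the first bound.

Deleting $e$ merges the regions of two white vertices $w,w'$. Every replacement of $e$ changes only the dissection of the union $Q$ of the cells containing $w$ or $w'$. Both dissections of $Q$ are $2$-fans. A pair $(Q,y)$ with $|Q|=m$ arises from at most $Cm^4$ pairs $(T,e)$. By Lemma~\ref{lem:fans}, the terms with $m\le\log^2n$ contribute at most $C(\log n)^{40}\cE(f)$. The other terms require a vertex lying in more than $\frac12\log^2n$ cells. By rotation invariance and the geometric tail of $\gamma_1$, this has probability $O(n^{-10})$.
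\end{proof}

\section{Rotating the pieces of a random cut}

\subsection{A cancellation identity}

For $M\subseteq T$, let $B_MT$ be obtained by rotating the dissection of each piece of $M$ by one vertex of that piece. Then $B_\varnothing=R$, and $B_T$ fixes $T$. On the set of dissections containing $M$, the map $B_M$ preserves the uniform measure. It also preserves the Dirichlet form $\cE_M$ of the flips that keep $M$.

For $\delta\in T\setminus M$, define $S_\delta T$ by $B_{M\cup\{\delta\}}T=B_MS_\delta T$. Explicitly, number the vertices of the piece containing $\delta$ cyclically, and write $\delta=(i,j)$. In the cells of the part $[i,j]$, the vertex $j$ is replaced by $i-1$. In the cells of $[j,i]$, the vertex $i$ is replaced by $j-1$. Put
\[
 V_Mh(T)=\sum_{\delta\in T\setminus M}\bigl(h(S_\delta T)-h(T)\bigr).
\]
Let $H_D$ be the event that some vertex lies in more than $D/2$ cells.

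\begin{lemma}\label{lem:slide}
For $D\ge2$, with norms and inner products conditioned on $M\subseteq T$,
\[
 |\langle g,V_Mh\rangle|\le CD^{18}\sqrt{\cE_M(g)\cE_M(h)}+n^C\|g\one_{H_D}\|\,\|h\| .
\]
\end{lemma}

\begin{proof}
The cells changed by $S_\delta$ form a fan at $j$ in $[i,j]$ and a fan at $i$ in $[j,i]$. Order both fans away from $\delta$. Let $Q_{ab}$ be the union of the first $a$ cells of the first fan and the first $b$ cells of the second. Let $\sigma_{ab}T$ be the result of applying the rule for $S_\delta$ inside $Q_{ab}$, as if $Q_{ab}$ were the whole piece. For the largest $a,b$ this is $S_\delta T$. Set $u_{ab}=h(\sigma_{ab}T)-h(T)$, with $u_{ab}=0$ if $ab=0$. Then
\[
 h(S_\delta T)-h(T)=\sum_{a,b\ge1}\Delta_{ab},\qquad
 \Delta_{ab}=u_{ab}-u_{a-1,b}-u_{a,b-1}+u_{a-1,b-1},
\]
where $a,b$ range up to the lengths of the two fans.

Group the terms of $\langle g,V_Mh\rangle$ by the subpolygon $Q=Q_{ab}$, of size $m=a+b$, and the dissection $y$ outside it. We claim that the sum of the $\Delta_{ab}$ in each group is zero.

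Renumber the vertices of $Q$ cyclically. For $j=i+qa+1$, let $x^+(i,j)$ consist of the fan at $j$ in $[i,j]$ and the fan at $i$ in $[j,i]$. Let $x^-(i,j)$ consist of the fan at $i$ in $[i,j]$ and the fan at $j$ in $[j,i]$. The terms of the group are indexed by $\delta=(i,j)$, with $T=(x^+(i,j),y)$. When their indices are positive, the maps $\sigma_{ab}$, $\sigma_{a-1,b}$, $\sigma_{a,b-1}$, $\sigma_{a-1,b-1}$ send $x^+(i,j)$ respectively to
\[
 x^-(i-1,j-1),\quad x^-(i-1,j-1-q),\quad x^-(i-1-q,j-1),\quad x^-(i-1-q,j-1-q).
\]
Let $U^\pm(a)=\sum_ih(x^\pm(i,i+qa+1),y)$. Summing over $i$ and $1\le a\le m-1$ counts each diagonal twice. The resulting coefficient of $U^-(a)-U^+(a)$ is
\[
 1-\one_{\{a\le m-2\}}-\one_{\{a\ge2\}}+\one_{\{2\le a\le m-2\}},
\]
which vanishes for $m\ge3$. For $m=2$ we have $U^+(1)=U^-(1)$. This proves the claim.

In each group we may therefore subtract from $g$ its value at a fixed fan of $Q$. The group has at most $Cm^2$ terms, so Lemma~\ref{lem:fans} bounds its sum by $Cm^3\sqrt{e_{Q,y}(g)e_{Q,y}(h)}$. Cauchy--Schwarz and \eqref{eq:overlap}, applied within the pieces, handle all groups with $m\le D$.

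In the remaining terms, $T\in H_D$. For fixed $\delta,a,b$, the map $T\mapsto\sigma_{ab}T$ is at most $n^C$-to-one, since $T$ is determined by the image and the $2$-fan $Q_{ab}$. Cauchy--Schwarz gives the second term of the bound.
\end{proof}

\subsection{Interpolation}

Let $M_p$ contain each diagonal of $T$ independently with probability $p$. Let $J_p$ be the event that some piece of $M_p$ has size greater than $n/2$.

\begin{proposition}\label{prop:interp}
We have $K(n)\le Cn^{18}$. Moreover, if $\|f\|=1$, $Lf=\lambda f$ and $f\circ R=\zeta f$, then for $p\le1/2$ and $D\ge2$,
\begin{equation}\label{eq:interp}
 |1-\zeta|\le\bigl(K^*(n/2)+CpD^{18}\bigr)\lambda+n^C\|f\one_{H_D}\|+2\E\bigl[|f|^2\one_{J_p}\bigr].
\end{equation}
\end{proposition}

\begin{proof}
Let $\varphi(s)=\E[\overline{f(T)}f(B_{M_s}T)]$, so that $\varphi(0)=\zeta$ and $\varphi(1)=1$. Given $M_s=M$, the dissection is uniform among those containing $M$. Differentiating the product measure gives
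\[
 \varphi'(s)=\frac1{1-s}\,\E\,\bigl\langle f,V_{M_s}(f\circ B_{M_s})\bigr\rangle ,
\]
with the conditional inner product. Also $\cE_M(f\circ B_M)=\cE_M(f)$ and $\E\,\cE_{M_s}(f)=(1-s)\lambda$. Lemma~\ref{lem:slide} yields
\[
 |\varphi'(s)|\le CD^{18}\lambda+\frac{n^C}{1-s}\|f\one_{H_D}\| .
\]
For $D=2n$ the last term is zero, and integration over $[0,1]$ gives $K(n)\le Cn^{18}$.

For \eqref{eq:interp}, integrate over $[0,p]$. It remains to bound $|1-\varphi(p)|$. The rotations $R_Q$ of the different pieces are commuting unitary operators, so
\[
 \Bigl|1-\prod_QR_Q\Bigr|\le\sum_Q|1-R_Q|.
\]
Outside $J_p$, this gives $|\langle f,f-f\circ B_M\rangle|\le K^*(n/2)\cE_M(f)$. On $J_p$, which is determined by $M$, use the bound $2\|f\|^2$.
\end{proof}

\subsection{Eigenfunctions avoid large degrees}

\begin{lemma}\label{lem:degree}
Fix $\varepsilon>0$. For large $n$, if $\|f\|=1$ and $Lf=\lambda f$ with $\lambda\le1$, then $\|f\one_{H_{n^\varepsilon}}\|\le\exp(-n^{\varepsilon/2})$.
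\end{lemma}

\begin{proof}
Fix a vertex $v$, and let $d$ be the number of cells containing it. We first show that, for every $g$,
\begin{equation}\label{eq:hardy}
 \E[d|g|^2]\le\Gamma\bigl(\cE(g)+\|g\|^2\bigr),\qquad\Gamma=C(\log n)^{19}.
\end{equation}
Let $\ell=\lceil2\log_2n\rceil+2$. For each $T$ and each union $Q$ of $\ell$ consecutive cells around $v$, define a random sequence $T_0=T,\dots,T_{\ell-1}$. Start from $Q_0=Q$, rooted at its side leaving $v$. Given $Q_s$, place a cell on its root side so that exactly one other side of the cell is not a side of $Q_s$. Choose uniformly among the $k-1$ ways to do this. The rest of $Q_s$ is $Q_{s+1}$, rooted at that side. Dissecting it as the fan at the first endpoint of its root gives $T_{s+1}$.

The dissections $T_s$ and $T_{s+1}$ differ only in $Q_s$, where both are $2$-fans. Fix $Q_s$ and the dissection outside it. There are at most $k\ell$ choices for the root of $Q_s$, and at most $(k-1)^s$ ways to trace back the path of $s$ placed cells. These data determine $T$, $Q$ and the random choices, which have probability $(k-1)^{-s}$. Lemma~\ref{lem:fans} and Cauchy--Schwarz give
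\[
 \sum_{T,Q}\E|g(T)-g(T_{\ell-1})|^2\le C\ell^{19}F_n\cE(g).
\]
In $T_{\ell-1}$, the cells of $Q$ form a path, and a dissection contains at most $n^2$ paths. Therefore
\[
 \sum_{T,Q}\E|g(T_{\ell-1})|^2\le n^22^{1-\ell}F_n\|g\|^2\le\tfrac12F_n\|g\|^2 .
\]
There are at least $d-\ell$ choices of $Q$ for each $T$, and \eqref{eq:hardy} follows.

We now use an exponential weight, as in Agmon's method~\cite{Agmon}. Put $\chi=e^{\beta d}$ and $g=\chi f$, with $0<\beta\le1$. At most $k^2d$ flips change $d$, each by one. Hence
\[
 \cE(g)=\lambda\|g\|^2+\tfrac12\E\sum_{T'\sim T}(\chi(T)-\chi(T'))^2\operatorname{Re}f(T)\overline{f(T')}
 \le\|g\|^2+C\beta^2\E[d|g|^2].
\]
For $\beta=c/\sqrt\Gamma$ with $c$ small, \eqref{eq:hardy} gives $\E[d|g|^2]\le4\Gamma\|g\|^2$. At least half of $\|g\|^2$ is thus carried by $\{d\le8\Gamma\}$, so $\|g\|^2\le2e^{16\beta\Gamma}$. It follows that $\E[|f|^2\one_{\{d>D/2\}}]\le2e^{16\beta\Gamma-\beta D}$. Sum over $v$.
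\end{proof}

\section{From rotations to a Poincar\'e inequality}

\begin{proposition}\label{prop:poincare}
For all $n\ge2$, we have $t(n)\le CnK^*(n)$.
\end{proposition}

\subsection{Marks and blocks}

Mark $j$ distinct uniform leaves and number them $1,\dots,j$. A \emph{junction} is a cell with at least two children whose subtrees contain marks. It is \emph{binary} if there are exactly two such children.

Cut the diagonal above every junction except the highest. The pieces are \emph{blocks}, and the one containing the root is the \emph{top} block. A \emph{port} of a block is a side that is a mark or the cut above another block. Let $\cB$ record the top block and the multiset of the other blocks, with their ports.

An \emph{assembly} attaches the other blocks, regarded as distinguishable, to distinct ports so as to form a tree. It also numbers the $j$ free ports. Every assembly gives a marked tree with the same $\cB$, and all such trees arise equally often. Thus, given $\cB$, the marked tree comes from a uniform assembly.

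\begin{lemma}\label{lem:moves}
If $f$ is invariant under $R$, then $\E\Var(f\mid\cB)\le C_j\,nK^*(n)\cE(f)$.
\end{lemma}

\begin{proof}
A move detaches a block, together with its descendants, and attaches it to a free port not among them. Moves and renumberings connect all assemblies. Indeed, we can put the blocks in their target positions with parents first. If the required port is occupied, first move its occupant away, which is possible because the parent has a second port. There are at most $C_j$ assemblies. Hence $\Var(f\mid\cB)$ is at most $C_j$ times the mean sum of squared increments over moves.

A move at a cut $\delta$ changes $T$ by a rotation of the piece above $\delta$, followed by a rotation of the polygon. So the average $\bar f_\delta$ of $f$ over rotations of that piece is the same before and after the move. It suffices to bound $\E\sum_{\text{cuts }\delta}|f-\bar f_\delta|^2$.

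Let $w(\delta)$ be the probability, given $T$, that marks $1$ and $2$ meet at the cell below $\delta$. It depends only on $\delta$ and the piece below it, and $\sum_\delta w(\delta)\le1$. The diagonal $\delta$ is a cut with probability at most $j^2w(\delta)$. Condition on $\delta$ and the piece below it, apply \eqref{eq:avg} to the piece above, and sum over $\delta$.
\end{proof}

Suppose that all junctions are binary. The marked tree then consists of three kinds of data. Its \emph{shape} is a plane binary tree with $j$ numbered leaves. The \emph{decoration} of a junction specifies its two marked children and the subtrees at its other children. The remaining cells form $2j-1$ \emph{branches}, each a possibly empty tree with one distinguished leaf. There are
\[
 b_m=(qm+1)F_m\sim c\mu^mm^{-1/2}
\]
branches of size $m$. We abbreviate ``Dirichlet--multinomial'' to DM.

\begin{lemma}\label{lem:limit}
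Fix $j\ge1$ and let $n\to\infty$. With probability tending to one, all junctions are binary. The law of the shape, decorations and branch sizes is within $o(1)$ in total variation of the following law. The shape is uniform, and the decorations are independent of it and i.i.d.\ with a fixed law. Given these, the branch sizes are DM with all parameters $1/2$ and the required total.
\end{lemma}

\begin{proof}
Divide all counts by $\mu$ raised to the size. The convolution of $e$ branch weights has order $n^{e/2-1}$. Convolving with the summable weights $F_m\mu^{-m}=O(m^{-3/2})$ of unmarked subtrees does not change this order. Binary shapes maximize $e$, so they dominate. The same bounds show that an unmarked subtree at a junction exceeds size $W$ with probability $O(W^{-1/2})$, and that a branch has size at most $W$ with probability $o(1)$. Finally, $b_m\mu^{-m}$ is asymptotic to a constant times the DM weight $\binom{m-1/2}{m}$. Let $n\to\infty$ and then $W\to\infty$.
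\end{proof}

\subsection{Reassembly forgets a junction}

Let $v$ be the junction at which marks $1$ and $2$ meet. Let $Z$ record, in order, the sizes of the $k$ possibly empty components of $T-v$, and which of them contain the two marks.

\begin{lemma}\label{lem:forget}
For every $\varepsilon>0$ there are $j$ and $n_0$ such that, for $n\ge n_0$ and every real $g$ with $\E g(Z)=0$,
\[
 \|\E[g(Z)\mid\cB]\|\le\varepsilon\|g(Z)\|.
\]
\end{lemma}

\begin{proof}
Number the non-top blocks at random, and let $A$ be the assembly. Let $A'$ be an independent uniform assembly of the same blocks, with data $Z'$. For any real $g$, we have $\|\E[g(Z)\mid\cB]\|^2=\E g(Z)g(Z')$. Below, $\eta$ denotes quantities that depend only on $j$ and tend to zero as $j\to\infty$, while $o(1)$ refers to $n\to\infty$.

\emph{Bounded functions.} We first show that, uniformly over $|g|\le\theta$ for fixed $\theta$,
\begin{equation}\label{eq:bounded}
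 \E g(Z)g(Z')\le(\E g(Z))^2+\eta\|g(Z)\|^2+o(1).
\end{equation}
At a cost $o(1)$, we may give the blocks the law in Lemma~\ref{lem:limit}. In each assembly, the junction of marks $1$ and $2$ divides the branches into three groups. A group with $r$ junctions has $2r+1$ branches. As $j\to\infty$, all three values of $r$ tend to infinity in probability. This follows from Lemma~\ref{lem:limit} for $k=3$ and two marks, applied to the shape.

Condition on $A$, $A'$ and the decorations. The total branch sizes in the intersections of the groups form a $3\times3$ DM table. The variable $Z$ is a function of its row sums, and $Z'$ of its column sums. Given the column sums, column $b$ distributes its units independently according to a Dirichlet vector $D_b$, and these vectors are independent. Put
\[
 \kappa=\max_{b,b'}\E\|D_b-D_{b'}\|_{\mathrm{TV}} .
\]
Consider the reversible chain that resamples the column sums given the row sums, and then the row sums given the column sums. Two states differing by the position of one unit can be coupled so that they coalesce with probability at least $1-\kappa$, and otherwise still differ by one unit. Its nontrivial eigenvalues are therefore at most $\kappa$~\cite[Theorem~13.1]{LP}. Hence the conditional correlation of $g(Z)$ and $g(Z')$ is at most $\sqrt\kappa$.

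Given $A$ and the shape of $A'$, a group of $A'$ with $r$ junctions consists, up to three branches, of the branches of a uniform sample of non-top blocks. By the variance bounds for sampling and for Dirichlet vectors, its vector $D_b$ is within $C(1+r)^{-1/2}$ in mean of a vector depending only on $A$. Thus $\E[\kappa\mid A]\le\eta$ for every $A$. By Cauchy--Schwarz, the mean conditional covariance is at most $\eta\|g(Z)\|^2+o(1)$.

The two conditional means are i.i.d.\ given the decorations $\omega=(\omega_b)$. Their product thus has mean $\E(\E[g(Z)\mid\omega]^2)$. Bounded shifts of the total or of the coordinates change a DM law with fixed parameters by $o(1)$ in total variation. So, up to $o(1)$ in $L^2$, the mean $\E[g(Z)\mid A,\omega]$ has the form $G(A,\omega_{b(A)})$, where $b(A)$ is the block at which the two marks meet. Consequently,
\[
 \E[g(Z)\mid\omega]=\sum_b\E_A\bigl[G(A,\omega_b)\one_{\{b(A)=b\}}\bigr]+o(1).
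\]
The summands are independent. Their total variance is at most $\max_b\Prob(b(A)=b)\,\E G^2\le\eta\|g(Z)\|^2+o(1)$. This proves \eqref{eq:bounded}.

\emph{Rare values.} Next we show that, for large $n$, all $z$ and all sets $S$,
\begin{equation}\label{eq:rare}
 \Prob(Z'\in S\mid Z=z)\le\eta+C_j\Prob(Z\in S).
\end{equation}
Condition on $Z=z$. With probability $1-o(1)$, uniformly in $z$, none of the marks $3,\dots,j$ falls in a component of $T-v$ of size less than $\sqrt n$. Apply Lemma~\ref{lem:limit} to the other components, treating the place of $v$ as a mark in the upper one. Call the non-top blocks of the junctions in the largest component \emph{eligible}. For a suitable $W=W(j)$, the following holds with probability at least $1-\eta$. All junctions other than $v$ are binary, with decorations of size at most $W$. There are at least $j/(3k)$ eligible blocks, each of size at least $n/W$.

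The shape of $A'$ is then uniform among plane trees with the given degrees. Replace $v$ in it by a fixed binary tree with as many leaves as $v$ has ports. If the block of $v$ is not the top block, this map to binary shapes is at most $j$-to-one. There are at least $cj$ times as many shapes in its domain as there are binary shapes. At most $k$ preimages of a binary shape have the two marks meeting at $v$. If the block of $v$ is the top block, the map is injective and reaches a fixed fraction of all binary shapes.

In both cases the image has bounded density with respect to the uniform binary shape. Hence, with probability at least $1-\eta$, the two marks meet in $A'$ at a non-top junction other than $v$, and all three groups have a number of junctions that grows with $j$. The binary non-top blocks are placed uniformly. So with probability at least $1-\eta$, each group contains an eligible block. Select the lowest-numbered one in each group.

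Condition on everything except these three blocks, but retain that they are binary and that their total size is $s\ge n/W$. They are then uniform among such triples. The number of binary blocks of size $m$ has order $\mu^m$, so each triple of sizes has probability at most $C/s^2$. The value of $Z'$ determines this triple. Thus, outside an event of probability $\eta$, each value $z'$ has probability at most $CW^2n^{-2}$, and its unmarked components have size at most $W$. For such $z'$, with marked component sizes $m_0,m_1,m_2$,
\[
 \Prob(Z=z')\ge\frac{b_{m_0}b_{m_1}b_{m_2}}{N^2F_n}\ge c_Wn^{-2}.
\]
This proves \eqref{eq:rare}.

\emph{Conclusion.} Normalize $\|g(Z)\|=1$, and write $g=g_1+g_2$ with $g_2=g\one_{\{|g|>\theta\}}$. By symmetry and \eqref{eq:rare},
\[
 \E g_2(Z)g_2(Z')\le\E\bigl[g_2(Z)^2\one_{\{|g(Z')|>\theta\}}\bigr]\le\eta+C_j\theta^{-2}.
\]
Also $|\E g_1(Z)|\le1/\theta$, so \eqref{eq:bounded} gives $\E g_1(Z)g_1(Z')\le\theta^{-2}+\eta+o(1)$. Choose $j$, then $\theta$, then $n_0$.
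\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:poincare}]
We may assume that $n$ is large. Let $f$ be a unit eigenfunction of $L$ with eigenvalue $\lambda=1/t(n)$, chosen to be an eigenfunction of $R$ as well. If $f\circ R\ne f$, then \eqref{eq:avg} proves the claim. Otherwise we may take $f$ real. Put $g(Z)=\E[f\mid Z]$. By rotation invariance, this is also the conditional expectation given the location of $v$.

With probability at least $c$, the root and the two marks split the boundary into three arcs, each containing at least a fifth of the sides. Each component of $T-v$ then misses one of these arcs. Thus, for every $T$ and every diagonal, the expected size of the component containing it is at most $sn$, for a constant $s<1$. Let $\tau=\max_{m<n}t(m)/m$. Tensorizing over the components gives
\[
 1-\|g(Z)\|^2=\E\Var(f\mid v)\le s\tau n\lambda .
\]
On the other hand, Lemmas~\ref{lem:moves} and~\ref{lem:forget} give
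\[
 \|g(Z)\|^2=\E\bigl[g(Z)(f-\E[f\mid\cB])\bigr]+\E\bigl[\E[g(Z)\mid\cB]f\bigr]
 \le\|g(Z)\|\Bigl(\sqrt{C_jnK^*(n)\lambda}+\varepsilon\Bigr).
\]
Combining the two bounds,
\[
 (1-2\varepsilon^2)\,t(n)/n\le s\tau+2C_jK^*(n).
\]
Fix $\varepsilon$ with $1-2\varepsilon^2>s$, and use induction on $n$.
\end{proof}

\section{Proof of the upper bounds}

\subsection{The relaxation time}

We prove that $K(n)$ is bounded, which is \eqref{eq:rot}. Propositions~\ref{prop:interp} and~\ref{prop:poincare} first give $t(n)\le Cn^{19}$. Lemma~\ref{lem:ent}, with $m=\lceil n^{1/21}\rceil$, then yields
\begin{equation}\label{eq:defect}
 \Ent(u^2)\le\beta\bigl(\cE(u)+\|u\|^2\bigr),\qquad\beta=Cn^{20/21}\log n .
\end{equation}

Let $f$ be a unit joint eigenfunction with $\lambda\le1$ and $\zeta\ne1$. We follow Gross's argument~\cite{Gross}. The function $u=|f|$ satisfies $Lu\le u$. For $2\le r\le4$, the Stroock--Varopoulos inequality gives
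\[
 \cE(u^{r/2})\le\frac{r^2}{4(r-1)}\langle u^{r-1},Lu\rangle\le2\|u\|_r^r .
\]
By \eqref{eq:defect},
\[
 \frac{d}{dr}\log\|u\|_r=\frac{\Ent(u^r)}{r^2\|u\|_r^r}\le\beta,
 \qquad\text{so}\qquad\|f\|_4\le e^{2\beta}.
\]

Take $p=n^{-1/100}$ and $h=n^{1/50}$. Given $T$, some piece of $M_p$ contains a path of more than $h$ diagonals with probability at most $n^2e^{-ph}$. Otherwise, on $J_p$, the tree has a connected set of more than $n/2$ cells with diameter at most $h$. Call this event $J'$.

On $J'$, the walk of $T$ spends more than $n/2$ steps in some window of length $qh$. Split the unconditioned walk into stretches of length $ah^2$. The local limit bound shows that each stretch has at most $C\sqrt a\,h^2$ visits to the window in conditional mean. For a large constant $a$, these means sum to at most $n/4$. Azuma's inequality and a union bound over windows give $\Prob(J')\le n^C\exp(-cn^{24/25})$. Since $24/25>20/21$,
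\[
 \E\bigl[|f|^2\one_{J_p}\bigr]\le n^2e^{-ph}+\|f\|_4^2\,\Prob(J')^{1/2}\le n^{-11}
\]
for large $n$.

Apply \eqref{eq:interp} with $D=n^{1/3600}$, and use Lemma~\ref{lem:degree}. This gives
\[
 |1-\zeta|\le\bigl(K^*(n/2)+Cn^{-1/200}\bigr)\lambda+n^{-10}.
\]
Recall that $|1-\zeta|\ge4/N$, and note that $|1-\zeta|\le2\lambda$ when $\lambda>1$. Hence, for large $n$,
\[
 K(n)\le\max\bigl\{2,\ (1+n^{-8})\bigl(K^*(n/2)+Cn^{-1/200}\bigr)\bigr\}.
\]
The errors are summable over dyadic scales, so $K$ is bounded. Proposition~\ref{prop:poincare} now gives $t(n)\le Cn$. The Dirichlet forms of $P_k$ and $P$ are at least $c\cE/n$, the latter by Lemma~\ref{lem:compare}. Both relaxation times are therefore $O(n^2)$.

\subsection{The mixing time}

We use the spectral profile argument of~\cite{GMT}. Let $h_t$ be the density of either chain at time $t$, from any start, and let $y_t=\log\|h_t\|^2\le Cn$. Jensen's inequality gives $\Ent(h_t^2)\ge y_t\|h_t\|^2$.

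We now have $\alpha(m)\le Cm\log m$ in Lemma~\ref{lem:ent}. Suppose that $y_t\ge C_0\log n$, with $C_0$ large. Choose $m$ of order $n\log n/y_t$, so that the second term in that lemma is at most $\frac12y_t\|h_t\|^2$. Then
\[
 \cE(h_t)\ge\frac{c\,y_t^2}{n\log^2n}\|h_t\|^2 .
\]
Both kernels are positive semidefinite: $P_k$ is lazy, and $P$ is a heat-bath chain. Therefore
\[
 y_{t+1}\le y_t-\frac{c\,y_t^2}{n^2\log^2n}.
\]
Thus $1/y_t$ increases by at least $c/(n^2\log^2n)$ at each step, and $y_t<C_0\log n$ after $O(n^2\log n)$ steps. By the spectral gap bound, another $O(n^2\log n)$ steps give $\|h_t-1\|\le1/2$. This proves the upper bounds in both theorems.

\section{Sharpness up to logarithmic factors}

\begin{proposition}\label{prop:lower}
For large $n$, there is a function $f$ on $\Omega_n$ with $|f|\le1$, $\Var(f)\ge c$ and $\cE(f)\le(\log n)^C/n$.
\end{proposition}

Together with Lemma~\ref{lem:compare} and the inequality $\tmix\ge(\trel-1)\log2$~\cite[Theorem~12.5]{LP}, this gives the lower bounds in both theorems. Holomorphic test functions go back to Hersch~\cite{Hersch}. The description of polynomials by chords is classical~\cite{Thurston}, and related random chord systems are studied in~\cite{FK}.

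\subsection{Random chord diagrams}

Put $\Lambda=q(n+1)$. A \emph{diagram} is a finite set of disjoint chords of the circle $\mathbb R/\Lambda\mathbb Z$, each cutting off an arc whose length is a multiple of $q$. The \emph{perimeter} $p_\rho$ of a region $\rho$ is the total length of its arcs, and is again a multiple of $q$. Give each chord counting measure for its length and Lebesgue measure for its position, and weight the diagram by $\prod_\rho q/p_\rho$. Let $\Xi(\Lambda)$ be the total mass, and let $X$ have the normalized law. This law is rotation invariant.

Encode a diagram by a path $Y$ on $[0,\Lambda]$ with slope $-1$. It starts at the perimeter of the region containing $0$. At the first endpoint $\theta$ of each chord, it jumps by the perimeter of the region just entered. The second endpoint is its first return to the level $Y(\theta-)$.

Thus $Y$ is a compound Poisson process with drift $-1$, conditioned to first hit zero at time $\Lambda$. Jumps of size $qj$ have intensity $x^j/j$, and the starting point has a law proportional to the same weights. The value of $x$ does not affect the conditioned law. We take $x=1/(q+1)$, which makes the mean drift zero. The hitting time theorem~\cite[Section~6.1]{Pitman} and the local limit theorem show that the conditioning event has probability of order $n^{-3/2}$, and that
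\begin{equation}\label{eq:Xi}
 \Xi(qm)\asymp\mu^mm^{-3/2}.
\end{equation}

Call $(i-1,i)$ the $i$th \emph{gap}. Since $\exp(\sum_jx^j/j)=(1-x)^{-1}$, the total jump in a gap is $q$ times a geometric variable. Let $E_0$ be the event that $Y(0)=q$ and no chord has an endpoint in $(\Lambda-q+1,\Lambda)$. Equivalently, $Y-q+1$ starts at $1$ and first hits zero at time $qn+1$. On $E_0$, the gap totals are $q\gamma_i$ for a unique $T\in\Omega_n$. Conditionally on $E_0$, this $T$ is uniform. Given $T$, the jump configurations in different gaps are independent, and the law in gap $i$ depends only on $\gamma_i$.

\subsection{A polynomial and its second coefficient}

We use three standard facts~\cite[Sections~1.8, 5.1 and 5.2]{LZ}. A branched covering of the sphere by a sphere, of degree $\Lambda$, with one point and a marked sheet over $\infty$, is equivalent to a unique polynomial $z^\Lambda+c_2z^{\Lambda-2}+\cdots$. This polynomial varies holomorphically when its distinct critical values move with fixed monodromy. Its coefficients are integral over the ring of polynomials in the critical values.

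Call a diagram \emph{generic} if its chords have distinct positions modulo $1$, as holds almost surely. Start with $\{|w|\ge1\}$ and the map $w^\Lambda$, and identify $t$ with $e^{2\pi it/\Lambda}$. Glue the two endpoints of each chord. The arcs of a region of perimeter $p$ now form a circle, which we cap by a disc carrying the map $z^p$. Let $\Phi_X$ be the resulting polynomial. Its nonzero critical values are $e^{2\pi i\theta}$, where $\theta$ runs over the chord positions. Define
\[
 \psi(X)=c_2(\Phi_X)/\Lambda .
\]

If all critical values of $\Phi$ lie in the closed unit disc, then $\Phi^{1/\Lambda}$ has a univalent inverse $w-(c_2/\Lambda)w^{-1}+\cdots$ on $\{|w|>1\}$. The area theorem therefore gives $|\psi|\le1$. Rotating $X$ by $t$ replaces $\Phi_X(z)$ by $e^{2\pi it}\Phi_X(e^{-2\pi it/\Lambda}z)$, so it multiplies $\psi$ by $e^{4\pi it/\Lambda}$. If $\partial_e$ denotes differentiation in the position of the chord $e$, it follows that
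\begin{equation}\label{eq:euler}
 \sum_{e\in X}\partial_e\psi=\frac{4\pi i}{\Lambda}\,\psi .
\end{equation}

\begin{lemma}\label{lem:hardy}
Let $X_0\subseteq X$ be generic diagrams, and suppose that $X\setminus X_0$ lies in one region of $X_0$, of perimeter $p$. Obtain $X_s$ by rotating these chords by $s$ along the circle formed by the arcs of that region. Then, apart from finitely many $s$,
\[
 \psi(X_s)=\psi(X_0)+\sum_{m\ge1}a_me^{2\pi ims/p}.
\]
The right side is absolutely continuous, with variation bounded in terms of $\Lambda$. In particular, averaging over $s\in\mathbb R/p\mathbb Z$,
\begin{equation}\label{eq:positive}
 \operatorname{avg}\,\operatorname{Im}\Bigl(\overline{\psi(X_s)}\,\frac{d}{ds}\psi(X_s)\Bigr)
 \ge\frac{2\pi}{p}\operatorname{avg}|\psi(X_s)-\psi(X_0)|^2 .
\end{equation}
\end{lemma}

\begin{proof}
Regard $X\setminus X_0$ as a diagram on the circle of length $p$, and let $\Theta$ be its polynomial. For $0<|\xi|\le1$, put $\Theta_\xi(z)=\xi^p\Theta(z/\xi)$. In the construction for $X_0$, cap the given region by $\{|\Theta_\xi|\le1\}$ with the map $\Theta_\xi$. This gives a polynomial $\Phi_\xi$, which equals $\Phi_{X_s}$ when $\xi=e^{2\pi is/p}$.

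The moving critical values are constant multiples of $\xi^p$, and they meet no other critical value for $0<|\xi|<1$. Thus $\Phi_\xi$ is holomorphic there. Its coefficients are bounded, so it extends to $\xi=0$. The limit has the critical values and monodromy of $\Phi_{X_0}$, and hence equals it.

The function $c_2(\Phi_\xi)/\Lambda$ is therefore holomorphic in the disc, bounded by one, and algebraic of degree bounded in terms of $\Lambda$. It extends continuously to the closed disc. On the circle, its real and imaginary parts are piecewise smooth, with boundedly many intervals of monotonicity. Finally, the left side of \eqref{eq:positive} equals $(2\pi/p)\sum_mm|a_m|^2$.
\end{proof}

Give each chord an independent label, \emph{kept} or \emph{removed}, with any fixed probabilities. For a region $\rho$ of the diagram of kept chords, let $X^\rho$ be $X$ with the removed chords inside $\rho$ deleted.

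\begin{lemma}\label{lem:sum}
We have
\[
 \E\sum_\rho\frac{|\psi(X)-\psi(X^\rho)|^2}{p_\rho}\le\frac2\Lambda .
\]
\end{lemma}

\begin{proof}
Multiply \eqref{eq:euler} by $\overline\psi$, and take imaginary parts and expectations. The terms are integrable by Lemma~\ref{lem:hardy}, and the right side is at most $4\pi/\Lambda$. The rotations in that lemma preserve perimeters, labels and Lebesgue measure. For a kept chord $e$, apply \eqref{eq:positive} with $X_0=X\setminus\{e\}$. This shows that the kept chords contribute a nonnegative amount. For the removed chords in $\rho$, apply it with $X_0=X^\rho$.
\end{proof}

\begin{lemma}\label{lem:nondeg}
For large $n$, we have $\Prob(E_0)\ge c$ and $\Var(\psi\mid E_0)\ge c$.
\end{lemma}

\begin{proof}
Let $W$ count the chords for which both arcs have length at least $\Lambda/4$. Cutting along one or two chords leaves independent diagrams. By \eqref{eq:Xi},
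\begin{gather*}
 \E W\asymp\frac{\Lambda}{\Xi(\Lambda)}\sum_{\Lambda/4\le m\le3\Lambda/4}\Xi(m)\Xi(\Lambda-m)\asymp\sqrt n,\\
 \E W(W-1)\le\frac{C\Lambda}{\Xi(\Lambda)}\sum\Xi(m_1)\,m_2\Xi(m_2)\,\Xi(m_3)\le Cn .
\end{gather*}
All lengths are positive multiples of $q$. In the second sum, $m_1+m_2+m_3=\Lambda$ and $m_1,m_3\ge\Lambda/4$.

Given that a chord $e$ is present, the diagram on each side of it has a rotation invariant law. Two applications of Lemma~\ref{lem:hardy} show that the conditional mean of $\psi$ is $\psi(\{e\})$. If $e$ cuts off a fraction $s$ of the circle, then
\[
 \Phi_{\{e\}}=(z-z_1)^{s\Lambda}(z-z_2)^{(1-s)\Lambda},\qquad s^s(1-s)^{1-s}|z_1-z_2|=1 .
\]
Thus $|\psi(\{e\})|=\frac12s(1-s)|z_1-z_2|^2\ge3/32$ for the chords counted by $W$. It follows that $\E[W|\psi|]\ge\frac3{32}\E W$, and Cauchy--Schwarz gives $\E|\psi|^2\ge c$.

With probability $1-o(1)$, at least $cn$ jumps have size $q$ and are followed by $q$ units of time without a jump. Indeed, this fails with exponentially small probability before conditioning. Moving the origin into the last of these $q$ units produces a diagram in $E_0$. So the set $G$ of origins that produce $E_0$ has measure at least $c\Lambda$. By rotation invariance, for every $z\in\mathbb C$,
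\[
 \E\bigl[|\psi-z|^2\one_{E_0}\bigr]
 =\E\,\frac1\Lambda\int_G|e^{-4\pi it/\Lambda}\psi-z|^2\,dt\ge c\,\E|\psi|^2-o(1).
\]
The last step holds because the integrand is below $\varepsilon^2|\psi|^2$ only on a set of measure $O(\varepsilon\Lambda)$. Both claims follow.
\end{proof}

\subsection{The energy of the test function}

\begin{proof}[Proof of Proposition~\ref{prop:lower}]
Define $f(T)=\E[\psi(X)\mid E_0,T]$. Put $\ell=\log^2n$ and $w=4k\ell$. Call $T$ \emph{good} if the following two conditions hold. First, $\gamma_i\le\ell$ for all $i$. Second, for every level $y$ and every interval on which $Y\ge y$ at integer times, there are at most $w^3$ such times with $Y\le y+w+1$. From that range, the unconditioned walk goes below $y$ within $w^2$ steps with probability at least $c$. Hence $T$ is good with probability $1-O(n^{-10})$.

Keep each chord with probability $\ell^{-5}$. Before conditioning, the perimeter of a region of the kept diagram is a first passage time of the process using only the removed jumps. That process has drift $-\ell^{-5}$ and exponential moments. The perimeter therefore exceeds $t$ with probability at most $C\exp(-ct\ell^{-10})$. So all $p_\rho\le\ell^{11}$, except with probability $O(n^{-10})$. Lemmas~\ref{lem:sum} and~\ref{lem:nondeg} give
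\begin{equation}\label{eq:cluster}
 \E\Bigl[\sum_\rho p_\rho|\psi(X)-\psi(X^\rho)|^2\Bigm|E_0\Bigr]\le\frac{C\ell^{22}}{n}.
\end{equation}

Let $T,T'$ be good and differ by a flip. The flip changes the smallest vertex of exactly one cell. Say that $\gamma_i$ decreases by one and $\gamma_j$ increases by one, with $i<j$; otherwise exchange $T$ and $T'$. Couple the diagrams $X,X'$ by using the same jumps and labels in all other gaps. Their paths agree outside $(i-1,j)$ and differ by $q$ on $[i,j-1]$.

In $T$, the leaves $i,\dots,j-1$ are those of the first at most $q$ children of the changed cell. Hence, with $y=Y(i-1)-q-1$, both paths are at least $y$ on $[i-1,j]$. On gaps $i$ and $j$, both are at most $y+w$. Let $I$ be the maximal interval containing $[i-1,j]$ on which the paths are at least $y$. Call a chord of either diagram \emph{low} if it starts in $I$ from a level in $[y,y+w]$. By goodness, there are at most $C\ell^4$ low chords.

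Consider a chord that is not low. There are three possibilities. Its span is disjoint from the interior of $I$, or its span contains $I$, or the path stays above $y+w$ on its span. In the last case the span misses gaps $i$ and $j$, and the two paths differ by a constant on it. In every case the chord belongs to both diagrams, with the same label. Moreover, it does not separate any two of the low chords and the gaps $i,j$.

Given $X$ and $X'$, all low chords are removed with probability at least $1/2$. On this event the kept diagrams coincide. One region $\rho$ contains both gaps and all low chords, and $X^\rho=(X')^\rho$. Since $\psi(X)-\psi(X')$ does not depend on the labels,
\begin{equation}\label{eq:couple}
 \E|\psi(X)-\psi(X')|^2\le4\,\E\sum_{\rho\supseteq\text{gap }i}|\psi(X)-\psi(X^\rho)|^2
 +4\,\E\sum_{\rho\supseteq\text{gap }j}|\psi(X')-\psi((X')^\rho)|^2 .
\end{equation}
The left side bounds $|f(T)-f(T')|^2$. From a good dissection, at most $k^2\ell$ flips decrease a given $\gamma_i$. A region $\rho$ contains at most $p_\rho$ gaps. Sum \eqref{eq:couple} over flips, use $|f|\le1$ for flips with a bad endpoint, and apply \eqref{eq:cluster}. This gives $\cE(f)\le C\ell^{23}/n$.

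The proof of \eqref{eq:couple} also applies with $T'=T$ and $j=i$, when $X'$ is obtained by resampling the jumps in gap $i$. The Efron--Stein inequality and \eqref{eq:cluster} then give
\[
 \E\bigl[\Var(\psi\mid E_0,T)\bigm|E_0\bigr]\le C\ell^{22}/n .
\]
By Lemma~\ref{lem:nondeg}, $\Var(f)\ge c-o(1)$. This proves the proposition, and with it Theorems~\ref{thm:main} and~\ref{thm:k}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Agmon} S.~Agmon, \emph{Lectures on Exponential Decay of Solutions of Second-Order Elliptic Equations}, Princeton University Press, 1982.

\bibitem{Aldous} D.~Aldous, Triangulating the circle, at random, \emph{Amer. Math. Monthly} 101 (1994), 223--233.

\bibitem{AFST} V.~L.~Alev, D.~Frishberg, M.~Sarantis and P.~Tetali, Faster mixing for triangulations via transport flows, arXiv:2605.02067, 2026.

\bibitem{AFFGJW} K.~Anand, W.~Feng, G.~Freifeld, H.~Guo, M.~Jerrum and J.~Wang, Rapid mixing of the flip chain over non-crossing spanning trees, \emph{SoCG 2025}, 8:1--8:18; arXiv:2409.07892.

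\bibitem{CGM} M.~Cryan, H.~Guo and G.~Mousa, Modified log-Sobolev inequalities for strongly log-concave distributions, \emph{Ann. Probab.} 49 (2021), 506--525.

\bibitem{DS} P.~Diaconis and L.~Saloff-Coste, Logarithmic Sobolev inequalities for finite Markov chains, \emph{Ann. Appl. Probab.} 6 (1996), 695--750.

\bibitem{EF} D.~Eppstein and D.~Frishberg, Improved mixing for the convex polygon triangulation flip walk, \emph{ICALP 2023}; arXiv:2207.09972.

\bibitem{FK} V.~F\'eray and I.~Kortchemski, The geometry of random minimal factorizations of a long cycle via biconditioned bitype random trees, \emph{Ann. H. Lebesgue} 1 (2018), 149--226.

\bibitem{GMT} S.~Goel, R.~Montenegro and P.~Tetali, Mixing time bounds via the spectral profile, \emph{Electron. J. Probab.} 11 (2006), 1--26.

\bibitem{Gross} L.~Gross, Logarithmic Sobolev inequalities, \emph{Amer. J. Math.} 97 (1975), 1061--1083.

\bibitem{Hersch} J.~Hersch, Quatre propri\'et\'es isop\'erim\'etriques de membranes sph\'eriques homog\`enes, \emph{C. R. Acad. Sci. Paris} 270 (1970), A1645--A1648.

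\bibitem{LZ} S.~K.~Lando and A.~K.~Zvonkin, \emph{Graphs on Surfaces and Their Applications}, Springer, 2004.

\bibitem{LP} D.~A.~Levin and Y.~Peres, \emph{Markov Chains and Mixing Times}, 2nd ed., American Mathematical Society, 2017.

\bibitem{MT} L.~McShine and P.~Tetali, On the mixing time of the triangulation walk and other Catalan structures, in \emph{Randomization Methods in Algorithm Design}, DIMACS Series 43, 147--160.

\bibitem{MRS} M.~Molloy, B.~Reed and W.~Steiger, On the mixing rate of the triangulation walk, in \emph{Randomization Methods in Algorithm Design}, DIMACS Series 43, 179--190.

\bibitem{Pitman} J.~Pitman, \emph{Combinatorial Stochastic Processes}, Lecture Notes in Mathematics 1875, Springer, 2006.

\bibitem{Thurston} W.~P.~Thurston, H.~Baik, Y.~Gao, J.~H.~Hubbard, K.~A.~Lindsey, L.~Tan and D.~P.~Thurston, Degree-$d$-invariant laminations, in \emph{What's Next? The Mathematical Legacy of William P. Thurston}, Princeton University Press, 2020.

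\end{thebibliography}

\end{document}
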